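# Rigidity of Schubert classes in all rational homogeneous varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the rigid and the Schur rigid Schubert varieties, smooth or singular, in every complex rational homogeneous variety $G/P$. Rigidity is equivalent to infinitesimal rigidity, and to the avoidance of an explicit list of patterns in the Weyl group. Schur rigidity requires one further condition, of rank two. We also answer a question of Coskun and Robles on which multiples of a Schubert class have irreducible representatives.

## 1. Introduction

A Schubert variety in $G/P$ is **rigid** if every subvariety with the same homology class is a $G$-translate of it. It is **Schur rigid** (or multi-rigid) if every subvariety whose class is a positive multiple of its class is a $G$-translate of it. Subvarieties are closed and irreducible throughout. The problem of finding the representatives of Schubert classes goes back to Borel and Haefliger [BH].

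### Previous results

- **Hermitian symmetric spaces.** After work of Walters [W] and Bryant [Br], Hong treated smooth Schubert varieties [H1] and many singular ones in Grassmannians [H2]. Robles–The [RT] and Robles [R] then classified the Schur rigid Schubert varieties. Coskun and Robles [CR] proved a dichotomy: either every multiple of a Schubert class has an irreducible representative, or no multiple greater than one does. They asked whether this holds in every $G/P$.
- **Classical types.** Coskun [C1] classified the rigid classes in Grassmannians. Coskun [C2] and Liu [L] treated orthogonal Grassmannians. Liu, Sheshmani and Yau [LSY1, LSY2] gave criteria for partial flag varieties of types $A,B,D$, and some symplectic examples.
- **Smooth Schubert varieties.** Hong–Mok [HM1, HM2] and Hong–Kwon [HK] treated Picard number one. In higher Picard number, Ding and Li [DL] proved rigidity when all marked roots are long, and studied both problems for subdiagram varieties.

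To my knowledge, neither classification was known for singular Schubert varieties in the non-Hermitian spaces of types $C$, $E$ and $F$. We solve both problems in general.

### Statement of results

Let $G$ be simple and simply connected. Fix $T\subset B=TU$, with roots $\Phi\supset\Phi^+$ and Weyl group $W$. Put $X=G/B$ and $X_w=\overline{BwB/B}$.

It suffices to treat this case. The dimension of the image of a subvariety in $G/P$ is determined by its class. So if $X_w$ is the preimage of a Schubert variety in $G/P$, every subvariety of class $r[X_w]$ is also a preimage. Thus, **for $G/P$, apply the theorems to the longest element $w$ of the coset**. For the same reason, a representative in a product is a product of representatives. To obtain rigidity up to $\operatorname{Aut}^0(G/P)$, take $G$ to be the universal cover of that group.

Fix $w\in W$ and set
$$I=\{\beta\in\Phi^+:w^{-1}\beta<0\},\qquad N=\Phi^+\setminus I .$$
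Simple roots in $I$ are *descents*, and those in $N$ are *ascents*. For a set $J$ of simple roots, write $w=w_Jv$ with $w_J\in W_J$ and $v$ shortest in $W_Jw$. The inversion set of $w_J$ is $I\cap\Phi_J$.

We say that $w$ **contains a pattern** if some connected subdiagram $J$ satisfies a row of the following table. We use Bourbaki's notation for $J$. In $D_3=A_3$ the root $\alpha_1$ is the middle node, in $D_4$ it is any end node, and in $B_2=C_2$ it is the long root.

| Pattern | Type of $J$ | Ascents in $J$ | Condition |
|---|---|---|---|
| (P) | $A_m$ or $C_m$, $m\ge3$ | $\alpha_1,\alpha_m$ | $\alpha_1+\dots+\alpha_m\in I$ |
| (D) | $D_m$, $m\ge3$ | $\alpha_1$ | $\varepsilon_1-\varepsilon_m,\ \varepsilon_1+\varepsilon_m\in I$ |
| (B) | $B_m$, $m\ge2$ | $\alpha_1$, and possibly $\alpha_m$ | $w_J^{-1}\varepsilon_1$ is negative or simple |
| (B′) | $B_3$ | $\alpha_3$ | $\varepsilon_2,\ \varepsilon_1+\varepsilon_3\in I$ |
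| (C) | $C_m$, $m\ge3$ | $\alpha_2$ | $w_J^{-1}(\varepsilon_1+\varepsilon_2)$ is negative, $\alpha_1$ or $\alpha_{m-1}$ |
| (C′) | $C_m$, $m\ge3$ | $\alpha_1,\alpha_2$ | $\varepsilon_1+\varepsilon_2\in I$ |
| (F) | $F_4$ | $\alpha_4$ | $w^{-1}\varepsilon_1$ is negative or simple |
| (G) | $G_2$ | either root | $w=s_1s_2$, or $3\le\ell(w)\le5$ |

In types $A,D,E$ only the first two rows occur.

Let $Q$ be the stabilizer of $X_w$. It is the standard parabolic subgroup whose Levi factor $L$ has the descents as simple roots. Let $\mathcal N$ be the normal sheaf of $X_w$. The action of $G$ gives an inclusion $\mathfrak g/\mathfrak q\subset H^0(X_w,\mathcal N)$.

**Theorem A.** *The following are equivalent:*

1. *$X_w$ is rigid;*
2. *$H^0(X_w,\mathcal N)=\mathfrak g/\mathfrak q$;*
3. *$w$ contains no pattern.*

A **flexible pair** is an ascent $\alpha$ and a descent $\gamma$ such that $s_\gamma\alpha\in I$.

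**Theorem B.** *$X_w$ is Schur rigid if and only if $w$ contains no pattern and has no flexible pair.*

**Theorem C.** *Let $\mathcal R(w)$ be the set of $r\ge1$ such that $r[X_w]$ is the class of a subvariety.*

1. *If $w$ has a flexible pair, then $\mathcal R(w)$ contains every positive integer.*
2. *Otherwise $\mathcal R(w)$ is finite. It equals $\{1\}$ if $G$ has type $A$, $C$, $D$, $E$ or $G_2$.*
3. *In type $B_4$ there is a $w$ with no flexible pair and $2\in\mathcal R(w)$.*

So the Coskun–Robles dichotomy holds in types $A,C,D,E,G_2$, but is false in general. Also, a singular Schubert variety with no pattern is not homologous to a smooth subvariety. If it has no flexible pair either, the same holds for all its multiples.

**Example.** Encode a Schubert variety $\{\dim(\Lambda\cap F_{a_i})\ge i\}$ of a Grassmannian by the binary word with ones in the positions $a_i$. Flexible pairs are the consecutive subwords $010$ and $101$. The only pattern is $0101$. This recovers the criteria of [C1] and [H2, RT, R].

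Several ideas have precedents. Kostant's theorem is used for rigidity in [H1, RT], and degeneration to a Borel-fixed cycle in [HM1]. Our constructions are related to the Tits transforms of [CR]. Most of the auxiliary varieties in §3 are two-orbit varieties from [A], and the weight analysis in §4 resembles that in [BC].

## 2. A differential equation for normal sections

Choose a regular dominant vector $\rho$. Put $h(\beta)=(\beta,w\rho)$ and $x_i=h(\varepsilon_i)$. A positive root $\beta$ lies in $I$ exactly when $h(\beta)<0$. In types $B_m$ and $C_m$ we take $\rho=(m,\dots,1)$, so that $(x_i)$ is a signed permutation. We write $e_\beta$ for root vectors, $\mathfrak n=\operatorname{Lie}U$, and $P_\gamma$ for minimal parabolic subgroups. Schubert varieties are normal and their intersections are reduced [BK].

In this section $G\ne G_2$. Long roots have squared length $2$, and short roots have squared length $1$.

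Call $\beta\in I$ **extreme** if it is neither $a+b$ nor $(a+b)/2$ for distinct $a,b\in I$. The extreme roots generate the convex cone spanned by $I$. Counting inversions gives, for $\beta\in I$,
$$\ell(w)-\ell(s_\beta w)=1+2\,\#\{\{a,b\}\subset I\setminus\{\beta\}: b=-s_\beta a\}.\tag{2.1}$$
Each pair counted here satisfies $a+b=\langle a,\beta^\vee\rangle\beta$. So for extreme $\beta$, the variety $X_{s_\beta w}$ is a divisor in $X_w$. By normality, the complete curve $C_\beta=\overline{\exp(\mathbb Ce_\beta)wB}$ then lies in the smooth locus $X_w^{\rm sm}$.

Call a pair $(\beta,\eta)$ **admissible** if $\eta\in N$, the root $\beta$ is extreme or lies in $N$, and $\eta+k\beta\notin I$ for all $k\geq 0$. All pairs in $N\times N$ are admissible.

The Killing form identifies $T^*_{gB}X$ with $\operatorname{Ad}(g)\mathfrak n$. The conormal space of $X_w$ at $wB$ is $\mathfrak n_w=\bigoplus_{\eta\in N}\mathbb Ce_\eta$. For a holomorphic section $\nu$ of $\mathcal N$ on an open subset of $UwB/B$, put
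$$\nu_y(u)=\langle\nu(uwB),\operatorname{Ad}(u)y\rangle\qquad(y\in\mathfrak n_w,\ u\in U).$$
Call $\nu$ a **branch** if it belongs to a finite family of local sections $\nu_i$ whose power sums $\sum_i\nu_i^k$ all extend to sections of $\operatorname{Sym}^k\mathcal N$ on $X_w^{\rm sm}$. Global sections are branches.

**Lemma 2.1.** *If $\nu$ is a branch and $(\beta,\eta)$ is admissible, then*
$$e_\beta\cdot\nu_{e_\eta}=\nu_{[e_\beta,e_\eta]},$$
*where $e_\beta$ acts as a left-invariant vector field on $U$.*

*Proof.* By admissibility, $\exp(-t\operatorname{ad}e_\beta)e_\eta\in\mathfrak n_w$ for all $t$. Consider
$$f(t)=\langle\nu(u\exp(te_\beta)wB),\operatorname{Ad}(u)e_\eta\rangle=\nu_{\exp(-t\operatorname{ad}e_\beta)e_\eta}(u\exp te_\beta).$$
If $\beta\in N$, the point does not move, so $f$ is constant. If $\beta$ is extreme, then $\operatorname{Ad}(u)e_\eta$ is conormal to $X_w$ along all of $uC_\beta\cong\mathbb P^1$. Its pairings with the power sums are therefore constant, so $f$ is locally constant. Now differentiate at $t=0$. ∎

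Call $\sigma\in N$ **primitive** if it is not the sum of an admissible pair.

**Lemma 2.2.** *Suppose that $\sigma$ is primitive and not simple. Then its support has type $B_m$, and $w$ contains pattern (B). If $m=2$, then $w$ has a flexible pair.*

*Proof.* In any decomposition of $\sigma$ into two positive roots, exactly one summand lies in $I$. Let
$$R=\{\beta\in I:(\sigma,\beta)>0,\ \operatorname{ht}\beta<\operatorname{ht}\sigma\}.$$
For $\beta\in R$ we have $\sigma-\beta\in N$, and $\sigma+\beta$ is not a root. So $R$ contains no extreme root.

We claim that $R$ is empty. Otherwise choose $\beta\in R$ of least height. If $\beta=a+b$ with $a,b\in I$, then $a$ or $b$ lies in $R$, which is impossible. So $2\beta=a+b$ with $a,b\in I$ long, labelled so that $\delta=a-\beta=\beta-b$ is a positive root.

Minimality gives $(\sigma,b)\le0$. Since $(\sigma,a)\le1$, it follows that $\sigma$ is short, $(\sigma,a)=1$, and $(\sigma,\beta)=(\sigma,\delta)=\frac12$. Minimality also gives $\delta\in N$. Hence $\sigma-\delta\in R$, and so $\operatorname{ht}\sigma\ge\operatorname{ht}(\beta+\delta)=\operatorname{ht}a$. This inequality is strict, because $\sigma-a$ is a root.

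The linear function $y\mapsto\operatorname{ht}y-(\sigma,y)\operatorname{ht}\sigma$ is thus negative at $a\in I$. But it is nonnegative on every extreme root, since none lies in $R$. This contradiction proves the claim.

Consequently, whenever $\sigma=\beta+\eta$ with $\beta\in I$ and $\eta\in\Phi^+$, the roots $\sigma,\beta$ are short and orthogonal, and $\eta$ is long. So $\sigma$ is a simple root of the system of short roots. By inspection of $B_n,C_n,F_4$, its support $J$ has type $B_m$ with $m\ge2$, and $\sigma=\varepsilon_1$.

In the coordinates of $w_J$ we have $x_1>0$ and $x_2,\dots,x_m<0$. Let $x_j$ be the largest of $x_2,\dots,x_m$. Then $\varepsilon_j$ is extreme. Since $(\varepsilon_j,\varepsilon_1-\varepsilon_j)$ is not admissible, $x_1+x_j<0$. Hence $x_1=1$.

Let $\alpha_i$ be the last ascent in $J$, so that $i<m$. Either $i=1$ or $x_i<0$, and in both cases $\{\alpha_i,\dots,\alpha_m\}$ carries pattern (B). If $m=2$, then $s_2\alpha_1=\varepsilon_1+\varepsilon_2\in I$. ∎

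## 3. Patterns give deformations

We prove $(1)\Rightarrow(3)$ in Theorem A. The first lemma reduces us to the case where $J$ is the whole diagram.

**Lemma 3.1.** *If $X_{w_J}\subset P_J/B$ is not rigid for the Levi subgroup $L_J$, then $X_w$ is not rigid.*

*Proof.* Write $w=w_Jv$, and consider
$$P_J/B\xleftarrow{\ p\ }P_J\times^BX_v\xrightarrow{\ \pi\ }X .$$
The map $\pi$ is an isomorphism over $P_JvB/B$. If $Y_J$ has class $[X_{w_J}]$, then $Y=\pi(p^{-1}Y_J)$ has class $\pi_*p^*[X_{w_J}]=[X_w]$. Moreover $Y$ determines $Y_J$, and $Y$ is stable under the radical of $P_J$.

Suppose that $Y$ is a translate of $X_w$. Its stabilizer is parabolic and contains $Z(L_J)^0$, so it contains a Borel subgroup of $L_J$. Hence $lY$ is $B$-stable for some $l\in L_J$. Then $lY=X_w$, and so $lY_J=X_{w_J}$. ∎

**Lemma 3.2.** *Let $M$ be a smooth projective $G$-variety with a unique $B$-fixed point $o$, whose stabilizer is $Q$. Assume that $O=Go$ is not all of $M$, and that every line bundle on $M$ which is ample on $O$ is ample. Suppose that a $B$-stable subvariety $Z\subset M$ meets $O$ properly, with intersection cycle*
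$$Z\cdot O=\overline{Bw^{-1}o}.$$
*Then $X_w$ is not rigid.*

*Proof.* Consider the irreducible variety $\{(gB,m):g^{-1}m\in Z\}$ and its projection to $M$. The fibre over $o$ has the expected dimension, and its cycle is $X_w$. Every nonempty closed $G$-stable subset of $M$ contains $o$. So all fibres have dimension $\ell(w)$.

The fibres therefore define an equivariant morphism from $M$ to the Chow variety of cycles of class $[X_w]$ [Kol, I.3]. These cycles are reduced and irreducible, since every effective class is a nonnegative integral combination of Schubert classes.

If $X_w$ were rigid, this morphism would be a retraction $M\to G/Q=O$. The pullback of an ample bundle would be ample on $O$, hence on $M$. The retraction would then be finite, contradicting $\dim M>\dim O$. ∎

In each application $M$ is a flag variety of a larger group, and its fundamental line bundles restrict to those of $O$. The $B$-fixed point is unique. In the first two cases below this is clear, and in the others $B$ contains a regular unipotent element of the larger group. It remains to find $Z$.

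**Patterns (D) and (B′).** Here $G/Q$ is a quadric in $M=\mathbb P(V)$, where $V$ is the vector or the spin representation respectively. The conditions give $k=|N|\le m-2$ for (D), and $k=|N|\le2$ for (B′). So $\overline{Bw^{-1}o}$ is the unique Schubert variety of codimension $k<\frac12\dim O$. It is the reduced section of $O$ by $Z=\mathbb P(E_k^\perp)$, where $E_k$ is the $B$-stable isotropic $k$-plane.

**Pattern (P).** We have $x_1>x_2$ and $x_2<\dots<x_m$. In type $A$ we also have $x_1<x_{m+1}<x_m$, and in type $C$ we have $x_1<-x_m<0$. Let $k$ be the last index with $x_k<x_1$, so that $2\le k\le m-1$. Every positive root involving $\alpha_k$ then lies in $I$.

The inversion set of $ww_0$ is $N$. Hence $ww_0=u_1u_2$, with $u_1$ and $u_2$ supported on the two sides of $\alpha_k$. By the subword property, an element lies above both $u_1$ and $u_2$ in the Bruhat order exactly when it lies above $u_1u_2$. So $X_w=X_{u_1w_0}\cap X_{u_2w_0}$, and this intersection is proper and reduced.

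Each $u_iw_0$ has a single ascent, namely $\alpha_1$ or $\alpha_m$. Let $Q_i$ be the corresponding maximal parabolic subgroup. Take $M=G/Q_1\times G/Q_2$, and let $Z$ be the product of the Schubert varieties indexed by $(u_iw_0)^{-1}$.

**Patterns (B), (C), (C′) and (F).** We use the inclusions $G\subset\tilde G$ of types $B_m\subset D_{m+1}$, $C_m\subset A_{2m-1}$ and $F_4\subset E_6$, and the following varieties.

| Pattern | $M$ | $O$ |
|---|---|---|
| (B), $\alpha_m\in I$ | quadric of dimension $2m$ | hyperplane section |
| (C) | $\operatorname{Gr}(2,2m)$ | isotropic planes |
| (F) | Cayley plane | hyperplane section |
| (C′) | flags $p\subset\Pi$ of dimensions $1,2$ in $\mathbb C^{2m}$ | $\Pi$ isotropic |
| (B), $\alpha_m\in N$ | one family of isotropic flags $p\subset F$ of dimensions $1,m+1$ in $\mathbb C^{2m+2}$ | $p\subset\mathbb C^{2m+1}$ |

In each case $O$ is a smooth divisor, cut out by a $G$-invariant section of a fundamental line bundle. To a Schubert cell of $M$ attach the $T$-weight $\mu$ of the dual line bundle at its fixed point. This weight is a short root if the point lies in $O$, and is zero otherwise. At $w^{-1}o$ it is the image under $w^{-1}$ of the highest short root.

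The Schubert cells of $M$ and $O$ are the attracting cells of the same one-parameter subgroup of $T$. The normal weight of $O$ at a fixed point is $-\mu$. Hence:

- If $\mu<0$, the cell meets $O$ transversally in one $B$-orbit. Its closure $Z$ meets $O$ in just the closure of this orbit, provided that all Schubert divisors of $Z$ have $\mu\le0$.
- If $\mu=0$, the cell misses $O$. For its closure $Z$, the cycle $Z\cdot O$ is given by Chevalley's formula.

*The first three rows.* Here $M$ is minuscule, so passing to a Schubert divisor adds a simple root to $\mu$. This settles all cases where the weight at $w^{-1}o$ is negative.

For the remaining cases we need a Schubert variety with $\mu=0$ whose only Schubert divisor has the prescribed simple weight. Its multiplicity is then one. In the quadric take $\mathbb P^m$. In the Grassmannian, with $B$-stable flag $E_\bullet$, take $\{E_1\subset\Pi\}$ for $\alpha_1$, and $\{\Pi\subset E_{m+1}\}$ for $\alpha_{m-1}$. In the Cayley plane take the eight-dimensional Schubert varieties of degrees $2$ and $5$. Each has a single Schubert divisor, and these divisors are the two Schubert varieties with $\mu$ simple [CR, Figure 1].

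*The fourth row.* The Schubert variety of $w^{-1}o$ is $Z=\{p\subset E_i,\ \Pi\subset E_j\}$, with $i<j$ and $i+j\ge2m+2$. It is a projective bundle over $\mathbb P(E_i)$, and the equation of $O$ is linear on its fibres. The equation vanishes on a whole fibre only over $\mathbb P(E_{2m-j})$, which is empty or has codimension at least two. So $Z\cap O$ is reduced and irreducible.

*The fifth row.* Index the cells by $\tilde w^{-1}o$, with $\tilde w$ longest in its coset, and put $\tilde x=\tilde w(m,\dots,1,0)$. Thus $\tilde x_2<\dots<\tilde x_{m+1}$, and $\mu$ has the sign of $\tilde x_1$. By (2.1) in type $D$, Schubert divisors come only from extreme inversions of $\tilde w$.

Suppose that $x_1<0$. The point $w^{-1}o$ is obtained by inserting $0$ among $x_2,\dots,x_m$, say in position $z$. The inversions whose reflections make $\tilde x_1$ positive are
$$\varepsilon_1-\varepsilon_j=(\varepsilon_1-\varepsilon_z)+(\varepsilon_z-\varepsilon_j)\quad(j>z),$$
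$$\varepsilon_1+\varepsilon_j=(\varepsilon_1+\varepsilon_z)+(\varepsilon_j-\varepsilon_z)\quad(1<j<z).$$
All the displayed summands are inversions. So none of these roots is extreme, as required.

Suppose that $x_1=1$. Define $Z$ by putting $\tilde x_1=0$ and inserting $1$ among $x_2,\dots,x_m$, in position $z$. Every inversion involving $\varepsilon_1$, other than $\varepsilon_1-\varepsilon_z$, is the sum of $\varepsilon_1-\varepsilon_z$ and another inversion. Chevalley's formula gives $Z\cdot O=\overline{Bw^{-1}o}$.

**Pattern (G).** If the ascent is $\alpha_1$, then $O$ is a five-dimensional quadric. Let $M$ be the six-dimensional quadric. According to the codimension, take for $Z$ a linear section of codimension $1$ or $2$, or a $\mathbb P^3$.

If the ascent is $\alpha_2$, let $M=\operatorname{OG}(2,7)$ be the variety of lines on the five-dimensional quadric. For $w=s_1s_2$, the variety $X_w$ is the preimage of such a line. Take for $Z$ the lines through the base point. The associated family consists of the preimages of all lines, so the multiplicity is one. For the longer elements, replace $Z$ successively by $P_\gamma Z$ as $w$ is replaced by $ws_\gamma$. This preserves the hypothesis of Lemma 3.2, because pushforward along $P_\gamma\times^BZ\to M$ commutes with intersection with $O$.

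This proves $(1)\Rightarrow(3)$.

## 4. Infinitesimal deformations give patterns

First we prove $(2)\Rightarrow(1)$. Let $Y$ have class $[X_w]$. The closure of its orbit in the Hilbert scheme contains a $B$-fixed point. This is a generically reduced scheme supported on $X_w$. Since $X_w$ is normal, the scheme is reduced by Hironaka's lemma [Ha, III.9.12]. Under (2), the orbit of $X_w$ is open in the Hilbert scheme, so it contains $Y$.

It remains to prove $(3)\Rightarrow(2)$. In type $G_2$, the elements without a pattern are $e,s_1,s_2,w_0$ and $s_2s_1$. The first four give preimages of points, for which (2) is clear. The last gives the preimage of a line in the adjoint variety. The normal bundle of this line is globally generated, of rank $4$ and degree $1$. So $h^0=5=\dim G/Q$.

For the rest of this section, assume that $G\ne G_2$ and that $H=H^0(X_w,\mathcal N)$ is larger than $\mathfrak g/\mathfrak q$. We find a pattern.

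### 4.1. A quadratic form

Let $\mathfrak u$ be the nilradical of $\mathfrak q$, so that $\mathfrak g/\mathfrak q=\mathfrak u^*$. Grade $\mathfrak u$ by the sum of the coefficients of the ascents.

Choose a $B$-eigenvector in $H/\mathfrak u^*$, of weight $-\sigma$. Since $L$ is reductive, it lifts to a weight vector $\nu\in H$ killed by $\mathfrak n\cap\mathfrak l$. Define
$$c(x,y)=\langle x\nu,y\rangle\qquad(x\in\mathfrak n,\ y\in\mathfrak u).$$
Then
$$c([x,x'],y)=c(x,[x',y])-c(x',[x,y]).\tag{4.1}$$
Lemma 2.1, evaluated at the identity, gives
$$c(e_\beta,e_\eta)=-\langle\nu(wB),[e_\beta,e_\eta]\rangle\quad\text{for admissible }(\beta,\eta).\tag{4.2}$$
Put $S(x,y)=c(x,y)+c(y,x)$ on $\mathfrak u$. By (4.1), $S$ is $\mathfrak n$-invariant. It is unchanged when an element of $\mathfrak u^*$ is added to $\nu$. By (4.2),
$$S(\mathfrak n_w,\mathfrak n_w)=0.\tag{4.3}$$

**Lemma 4.1.** *If $S=0$, then $w$ contains pattern (B). If $S\ne0$ and $\sigma$ is not a root, then*
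$$c(x,y)=\frac{\deg x}{\deg\sigma}\,S(x,y)$$
*for homogeneous $x,y\in\mathfrak u$.*

*Proof.* Suppose first that $c$ is nonzero on $\mathfrak u\times\mathfrak u$. Then $\deg\sigma\ge2$. The form
$$\Lambda(x,y)=c(x,y)-\frac{\deg x}{\deg\sigma}S(x,y)$$
is skew. It satisfies (4.1) because $S$ is invariant. So it is a $2$-cocycle on $\mathfrak u$, invariant under $\mathfrak n\cap\mathfrak l$.

By Kostant's theorem [K, Theorem 5.14], the highest weight vectors of $H^2(\mathfrak u,\mathbb C)$ are the forms $e_\alpha^*\wedge e_\eta^*$. Here $\eta=s_\alpha\gamma$, the roots $\alpha\ne\gamma$ are simple, and $\alpha,\eta$ are roots of $\mathfrak u$. Their weights have multiplicity one in $\bigwedge^2\mathfrak u^*$. So if $\Lambda$ is not exact, then $\Lambda(e_\eta,e_\alpha)\ne0$ for such a pair.

Any decomposition of $\eta$ as a sum or half-sum of two distinct positive roots involves $\alpha\in N$. Hence $\eta$ is extreme or lies in $N$. As $\alpha+\eta$ is not a root, (4.2) gives $c(e_\eta,e_\alpha)=0$. Also $S(e_\eta,e_\alpha)=0$. If $\eta=\gamma$ this follows from (4.3), and otherwise it follows from invariance, since $e_\eta\in[\mathfrak n,e_\alpha]$. This contradiction shows that $\Lambda$ is exact.

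If $\sigma$ is not a root, exactness means $\Lambda=0$. This proves the second assertion.

If $S=0$, exactness lets us subtract an element of $\mathfrak u^*$ to make $\nu$ invariant under $\mathfrak u$. When $c$ vanishes on $\mathfrak u\times\mathfrak u$, it is already invariant. So the $L$-module $H^{\mathfrak u}$ is not contained in $\mathfrak u^*$, and it has a highest weight vector $\nu'\notin\mathfrak u^*$.

This section is $U$-invariant, so it is determined by its nonzero value at $wB$. Its weight is therefore $-\sigma'$ for some $\sigma'\in N$. By Lemma 2.1, $\sigma'$ is primitive. It is not simple, since otherwise $\nu'$ would be a multiple of the $U$-invariant section given by $e_{-\sigma'}$. Now apply Lemma 2.2. ∎

From now on $S\ne0$. Let $J$ be the support of $\sigma$, and put
$$\Omega=\{\beta\in\Phi(\mathfrak u):\ \sigma-\beta\in\Phi(\mathfrak u),\ S(e_\beta,e_{\sigma-\beta})\ne0\}.$$
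Comparable positive roots are joined by a chain of roots with simple differences. Invariance of $S$ therefore gives
$$\beta\in\Omega,\quad\beta'\in\Phi(\mathfrak u),\quad\beta'\le\beta\quad\Longrightarrow\quad\beta'\in\Omega.\tag{4.4}$$
In particular, $\alpha$ and $\sigma-\alpha$ lie in $\Omega$ for every ascent $\alpha\in J$. If $J$ were disconnected, this would force $\sigma$ to be a sum of two ascents, contrary to (4.3). So $J$ is connected.

We now work inside $\Phi_J$, with the coordinates $x_i$ of $w_J$. In type $F_4$ we write $abcd$ for $a\alpha_1+b\alpha_2+c\alpha_3+d\alpha_4$.

### 4.2. The possible weights

**Lemma 4.2.** *One of the following holds.*

| Case | $J$ | Ascents in $J$ | $\sigma$ |
|---|---|---|---|
| (a) | a path with $m\ge3$ nodes | the two ends | $\alpha_1+\dots+\alpha_m$ |
| (b) | $D_m$ or $B_m$ | $\alpha_1$ | $2\varepsilon_1$ |
| (c) | $B_3$ | $\alpha_2$ | $\alpha_1+2\alpha_2+\alpha_3$ |
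| (d) | $B_3$ | $\alpha_3$ | $\varepsilon_1+\varepsilon_2+\varepsilon_3$ |
| (e) | $C_m$, $m\ge3$ | $\alpha_2$, and possibly $\alpha_1$ | $\varepsilon_1+\varepsilon_2$ |
| (f) | $F_4$ | $\alpha_4$ | $\varepsilon_1=1232$ |

*Proof.* Let $\mathfrak u_1$ be the span of the root vectors of $\Phi_J$ of degree one.

**Degree two, $J$ simply laced.** We have $(\sigma,\beta)=|\sigma|^2/2$ for all $\beta\in\Omega$. By (4.4), each descent in $J$ is a difference of two elements of $\Omega$. So it is orthogonal to $\sigma$.

If $J$ has two ascents, each ascent $\alpha$ lies outside the support of $\sigma-\alpha$ and is adjacent to that support. So $\sigma$ is a root. It is dominant and pairs nontrivially with two simple roots. This gives (a) in type $A$.

Suppose that $\alpha$ is the only ascent, and put $\theta=\sigma-\alpha$. By (4.3), $\theta\ne\alpha$. There are three possibilities.

- If $(\theta,\alpha)=1$, then $e_\theta\in[\mathfrak n,e_\alpha]$, so $S(e_\theta,e_\alpha)=0$. This is impossible.
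- If $(\theta,\alpha)=-1$, then $\sigma$ is the highest root. The irreducible module $\mathfrak u_1$ of the derived Levi subgroup then has an invariant symplectic form, the bracket, as well as the invariant symmetric form $S$. This contradicts Schur's lemma.
- If $(\theta,\alpha)=0$, then $\sigma=2\omega_\alpha$ and $|\omega_\alpha|^2=1$. This characterizes the vector weight of $D_m$, and gives (b).

**Degree two, $J$ not simply laced.** Suppose that there are two ascents. Removing either from $J$ leaves the support of a root, so they are the two ends. In types $B_m$ and $C_m$, the root $\sigma-\alpha_m$ has full support in $A_{m-1}$, which gives (a). In $F_4$ we get $\sigma=1111$ or $1121$. The latter violates (4.4), since $1100\le1120$ and $1121-1100$ is not a root.

If there is one ascent $\alpha$, then $S$ is a highest weight vector of $\operatorname{Sym}^2\mathfrak u_1^*$, and $\sigma\ne2\alpha$ by (4.3). The standard decompositions of these symmetric squares give the following list. Terms with index zero are omitted.

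| $J,\ \alpha$ | $\mathfrak u_1$ | Possible $\sigma\ne2\alpha$ |
|---|---|---|
| $B_m,\ \alpha_k$, $k<m$ | $\mathbb C^k\otimes\mathbb C^{2(m-k)+1}$ | $2\varepsilon_k$, $\ \alpha_{k-1}+2\alpha_k+\alpha_{k+1}$ |
| $B_m,\ \alpha_m$ | $\mathbb C^m$ | none |
| $C_m,\ \alpha_k$, $k<m$ | $\mathbb C^k\otimes\mathbb C^{2(m-k)}$ | $\varepsilon_{k-1}+\varepsilon_k$, $\ \alpha_{k-1}+2\alpha_k+\alpha_{k+1}$ |
| $C_m,\ \alpha_m$ | $\operatorname{Sym}^2\mathbb C^m$ | $2\alpha_{m-1}+2\alpha_m$ |
| $F_4,\ \alpha_1$ | $\bigwedge^3_0\mathbb C^6$ | $2220$ |
| $F_4,\ \alpha_2$ | $\mathbb C^2\otimes\operatorname{Sym}^2\mathbb C^3$ | $0220$, $1210$ |
| $F_4,\ \alpha_3$ | $\mathbb C^3\otimes\mathbb C^2$ | $0121$ |
| $F_4,\ \alpha_4$ | spin module of $B_3$ | $1232$ |

The entries with full support give (b), (c), (e) and (f).

**Degree at least three.** Since $\mathfrak u$ is generated in degree one, the form $\tau(x,y,z)=S([x,y],z)$ is nonzero. It is alternating and $\mathfrak n$-invariant. If $\tau(e_a,e_b,e_d)\ne0$, then $\sigma=a+b+d$, and all three pairwise sums are roots.

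If one of $a,b,d$ were long, we would get $|\sigma|^2\le0$. So all three are short, with mutual inner products $0$ or $-\frac12$. Three obtuse pairs would give $\sigma=0$. Exactly one obtuse pair would give two long pairwise sums with inner product $\frac12$. Two possibilities remain.

*No obtuse pair.* Then $a,b,d$ are the only short roots having inner product $1$ with $\sigma$. So $\tau$ is a multiple of $e_a^*\wedge e_b^*\wedge e_d^*$. By invariance, $\{a,b,d\}$ is a lower set in $\Phi(\mathfrak u)$. The differences of its elements are long roots. It is therefore a chain, starting at a short ascent and adding two long descents in turn. This is (d).

*Two obtuse pairs.* Then $\sigma$ is a short root, and $J$ has type $C_m$ or $F_4$. Recall that $\sigma-\alpha$ is a root for each ascent $\alpha\in J$.

In $C_m$ we have $\sigma=\varepsilon_1+\varepsilon_j$. Degree at least three forces $j<m$, with ascents $\alpha_1$ and $\alpha_j$. If $j>2$, then (4.4) puts $\alpha_{j-1}+\alpha_j$ in $\Omega$, although $\sigma-\alpha_{j-1}-\alpha_j$ is not a root. So we are in (e).

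In $F_4$, each short root with full support is excluded as follows.

- For $1111$, the only possible ascents are $\alpha_1,\alpha_4$, so the degree is at most two.
- For $1121$, the root $\alpha_3$ must be an ascent. Then $0110\in\Omega$, but $1011$ is not a root.
- For $1221$, the ascents must be $\alpha_2,\alpha_4$. Then $0011\in\Omega$, but $1210$ is not a root.
- For $1232$, the root $\alpha_3$ must be an ascent. Then $0120\in\Omega$, but $1112$ is not a root.
- For $1231$, the only ascent is $\alpha_3$. Then $\tau$ is a highest weight vector of $\bigwedge^3(\mathbb C^3\otimes\mathbb C^2)^*$, whose highest weights are $-1230$ and $-0131$. ∎

### 4.3. The conditions on $w$

If $\sigma$ is a root in $N$, subtract from $\nu$ a multiple of the section given by $e_{-\sigma}$, so that $\nu(wB)=0$. In all other cases this vanishing is automatic. Then (4.2) gives
$$c(e_\beta,e_{\sigma-\beta})=0\quad\text{if }\beta\text{ is extreme},\ \sigma-\beta\in N,\ \sigma+\beta\notin I.\tag{4.5}$$
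We also use repeatedly that, by (4.3), $\beta$ and $\sigma-\beta$ cannot both lie in $N$ when $\beta\in\Omega$.

**Cases (b), (c) and (d).** Here $\sigma$ is not a root. By Lemma 4.1 and (4.5), there is no extreme $\beta\in\Omega$ with $\sigma-\beta\in N$.

- In (b) for $B_m$, we have $\varepsilon_1=\sigma-\varepsilon_1\in\Omega$. So $\varepsilon_1\in I$, which is pattern (B).
- In (b) for $D_m$, suppose that one of $\varepsilon_1\pm\varepsilon_m$ lies in $N$. Then all $\varepsilon_1-\varepsilon_j$ with $1<j<m$ lie in $N$, and the other root is extreme. So both lie in $I$, which is pattern (D).
- In (c), if $\alpha_2+\alpha_3\in N$, then $\alpha_1+\alpha_2$ is extreme. So $\alpha_2+\alpha_3\in I$, which is pattern (B) on $\{\alpha_2,\alpha_3\}$.
- In (d), suppose that one of $\varepsilon_2$ and $\varepsilon_1+\varepsilon_3$ lies in $N$. Then $\varepsilon_3$ and $\varepsilon_2+\varepsilon_3$ lie in $N$, and the other root is extreme. So both lie in $I$, which is pattern (B′).

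**Case (a).** In type $F_4$, we have $\sigma-\alpha_4=1110\in I$, which gives pattern (B). In the other types, $\sigma\in I$ gives (P) or (B). So assume that $\sigma\in N$.

Put $p_i=\alpha_1+\dots+\alpha_i$ and $q_{i+1}=\sigma-p_i$, for $1\le i<m$. These roots lie in $\Omega$. For an interior node $\gamma$ we have $c(e_\gamma,\cdot)=0$, because $\sigma-\gamma$ is not a root. By (4.1), the numbers $c(e_{p_i},e_{q_{i+1}})$ are all zero or all nonzero. The same holds for the numbers $c(e_{q_{i+1}},e_{p_i})$. Since $S\ne0$, the two families cannot both vanish.

We have $p_{m-1},q_2\in I$. Let $p$ be the lowest $p_i$ in $I$, and let $q=q_j$ be the lowest $q_i$ in $I$. The root $p$ is extreme.

*Type $A$.* The root $q$ is also extreme. So (4.5) makes both families vanish, a contradiction.

*Type $C$.* If $x_{m-1}<0$, then $\{\alpha_{m-1},\alpha_m\}$ carries pattern (B). Otherwise $q_{m-1}\in N$, so $p\ne p_{m-1}$, and $\sigma+p$ is not a root. The root $q=\varepsilon_j+\varepsilon_m$ is extreme because $2\varepsilon_m\in N$, and $\sigma+q$ is not a root. Again both families vanish.

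*Type $B$.* The first family vanishes by (4.5). So either $q=\varepsilon_j$ is not extreme, or $\varepsilon_1+\varepsilon_j\in I$. For $k>j$ we have $q_k\in N$, hence $p_{k-1}\in I$, that is, $x_1<x_k$. If $q$ is not extreme, then $x_j+x_k<0$ for some $k>j$. In both cases $x_1+x_j<0$. Thus
$$x_2<\dots<x_j<-x_1<0<x_1<x_{j+1}<\dots<x_m.$$
So $x_1=1$, which is pattern (B).

**Case (e).** If $\sigma\in I$, we have (C) or (C′). So assume that $x_1+x_2>0$.

For $k\in\{\pm3,\dots,\pm m\}$, put $a_k=\varepsilon_1-\varepsilon_k$ and $b_k=\varepsilon_2+\varepsilon_k$, where $\varepsilon_{-k}=-\varepsilon_k$. These roots lie in $\Omega$, and $a_k+b_k=\sigma$. The vectors $e_{b_k}$ span the standard module of $\mathfrak{sp}_{2m-4}$. On this module define
$$c'(y,y')=c([e_{\alpha_1},y],y'),\qquad c''(y,y')=c(y,[e_{\alpha_1},y']).$$
For $i\ge3$ we have $c(e_{\alpha_i},\cdot)=0$, since $\sigma-\alpha_i$ is not a root. So both forms are highest weight vectors of weight zero for $\mathfrak{sp}_{2m-4}$. They are therefore multiples of the symplectic form. They are not both zero, since $a_k\in\Omega$.

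By (4.5), $c'=0$ if some $a_k$ is extreme, and $c''=0$ if some $b_k$ is extreme. Equation (4.1) also gives
$$c(e_{\alpha_1},[y,y'])=(c'+c'')(y,y'),\tag{4.6}$$
$$c([y,y'],e_{\alpha_1})=-2c''(y,y')\quad\text{if }\alpha_1\text{ is an ascent}.\tag{4.7}$$

Suppose that $\alpha_1$ is an ascent. Then $x_1>0$, while $2\varepsilon_2$ and $a_{-3}$ lie in $I$ by (4.3). The lowest $a_k$ in $I$ is extreme, so $c'=0$. If some $\varepsilon_2-\varepsilon_l$ with $l\ge3$ lies in $I$, the lowest one is extreme, so $c''=0$. Otherwise $2\varepsilon_2$ is extreme, and $c''=0$ by (4.5) and (4.7). This is a contradiction.

So $\alpha_1$ is a descent, and $x_2>|x_1|$. If no $b_k$ lies in $I$, then every $a_k$ does. This gives $x_1<x_3<\dots<x_m<0$. Hence $(x_1,x_2)=(1-m,m)$, and $w_J^{-1}\sigma=\alpha_1$.

Otherwise the lowest $b_k$ in $I$ is extreme, because $2\varepsilon_2\in N$. So $c''=0$ and $c'\ne0$. Applying (4.5) to $\beta=\alpha_1$ and using (4.6), we get $2\varepsilon_1\in I$, that is, $x_1<0$. No $a_l$ with $l\ge3$ lies in $I$, for the lowest one would be extreme. Hence all $b_l$ with $l\ge3$ lie in $I$. So $(x_1,x_2)=(-1,2)$, and $w_J^{-1}\sigma=\alpha_{m-1}$.

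Both outcomes are pattern (C).

**Case (f).** We have $x_2<x_3<x_4<0$, and $\Omega$ consists of the eight roots $\frac12(1,\pm1,\pm1,\pm1)$. Suppose that (F) fails. Then $\varepsilon_1$ is a sum of two roots on which $h$ is positive. By (4.3), these have the form $\varepsilon_1\mp\varepsilon_k$ and $\pm\varepsilon_k$. Hence $x_1+x_4>0$.

Applying (4.5) to $\alpha_3=\varepsilon_4$ gives $c(e_{\alpha_3},\cdot)=0$. The same vanishing holds for $\alpha_1$ and $\alpha_2$ by weights. So $c$ is a nonzero invariant form on the spin module $\mathfrak u_1$, and is therefore nondegenerate.

Let $\beta=\frac12(1,1,-1,-1)$. Then
$$2h(\sigma-\beta)=(x_1+x_4)+(x_3-x_2)>0,$$
so $\beta\in I$. Every root of $\Omega$ below $\beta$ is also below $\sigma-\beta$, so it lies in $N$. Each expression of $\beta$ as a half-sum of distinct positive roots involves $\varepsilon_1-\varepsilon_3$ or $\varepsilon_1-\varepsilon_4$, and both lie in $N$. So $\beta$ is extreme, and (4.5) contradicts nondegeneracy.

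This completes the proof of Theorem A. ∎

## 5. Multiples of a Schubert class

### 5.1. Flexible pairs

*Proof of Theorem C(1).* Let $(\alpha,\gamma)$ be a flexible pair, and put $z=s_\gamma w$. Then $s_\alpha z<z$. Consider
$$\Sigma=P_\alpha\times^BP_\gamma/B\xleftarrow{\ p\ }P_\alpha\times^BP_\gamma\times^BX_z\xrightarrow{\ \pi\ }X.$$
The ruled surface $\Sigma$ has a fibre $f$ and a section $e=P_\alpha/B$, with $e^2=-a$, where $a=-\langle\gamma,\alpha^\vee\rangle$. We have $\pi_*p^*[f]=[X_w]$. We also have $\pi_*p^*[e]=0$, because $P_\alpha X_z=X_z$.

For $r\ge a$, a general curve $C\in|e+rf|$ is irreducible and meets the open cell. Since $\ell(s_\alpha s_\gamma z)=\ell(z)+2$, the map $\pi$ is birational on $p^{-1}C$. The image has class $r[X_w]$.

The only case left is $r=2$ and $a=3$. Then $G=G_2$ and $w=s_2s_1\cdots$ has length $2,3,4$ or $5$. Take, respectively, the preimage in $X$ of:

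- a conic in the adjoint variety, obtained by smoothing two incident lines;
- a general quadric surface in the five-dimensional quadric;
- the locus in the adjoint variety of special lines meeting that surface;
- a general quadric section of the adjoint variety.

The third has the required class because a general such line meets the surface only once. ∎

In type $G_2$, the elements without a flexible pair are $e,s_1,s_2,w_0$. They give preimages of points and are Schur rigid.

In §§5.2–5.4 we therefore assume that $G\ne G_2$, that **$w$ has no flexible pair**, and that $Y$ is a subvariety of class $r[X_w]$.

### 5.2. A monodromy argument

Let $C^v=B^-vB/B$, with closure $X^v$. By Kleiman transversality, for general $g$ the variety $g^{-1}Y$ meets $C^w$ in $r$ points. It misses every other $C^v$ with $\ell(v)\ge\ell(w)$.

For an ascent $\alpha$, the additive character of $U^-$ belonging to $-\alpha$ descends to a function $\chi_\alpha$ on $C^w$.

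**Lemma 5.1.** *For general $g$, the function $\chi_\alpha$ is constant on $g^{-1}Y\cap C^w$.*

*Proof.* The variety $\{(g,z)\in G\times C^w:gz\in Y\}$ is irreducible, since it fibres over $Y\times C^w$ with fibre $B$. So the values of $\chi_\alpha$ form a single algebraic function on $G$. We claim that, for general $g$ and every simple root $\gamma$, all its local determinations are rational along the coset $gP_\gamma^-$.

If $\gamma$ is an ascent, then $P_\gamma^-$ preserves $X^w$. The values at $gp$ are $\chi_\alpha(p^{-1}z_i)$, where the $z_i$ are the points of $g^{-1}Y\cap X^w$. These are rational in $p$.

If $\gamma$ is a descent, the projective set $K=g^{-1}Y\cap X^{s_\gamma w}$ lies in the orbit
$$P_\gamma^-wB/B=C^{s_\gamma w}\cup C^w.$$
Let $V$ be the vector group quotient of $R_u(P_\gamma^-)$ whose roots are those of the form $-(\alpha+k\gamma)$. The group $P_\gamma^-$ acts on $V$ by affine transformations.

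Both ends $\alpha$ and $s_\gamma\alpha$ of this root string lie in $N$, so the whole string does. Hence the stabilizer of $wB$ fixes $0\in V$. We get an equivariant morphism $\psi:P_\gamma^-wB/B\to V$, whose $(-\alpha)$-coordinate on $C^w$ is $\chi_\alpha$. Since $K$ is projective, $\psi(K)$ is finite. The values at $gp$ are coordinates of points of $p^{-1}\psi(K)$. This proves the claim.

Suppose that the algebraic function is not single-valued. As $G$ is simply connected, purity of the branch locus gives a divisor $E\subset G$ with nontrivial local monodromy. The groups $P_\gamma^-$ generate $G$, so the cosets of one of them are transverse to $E$ at its general point. A small loop around $E$ inside such a coset has trivial monodromy by the claim. This is a contradiction. ∎

### 5.3. Proof of Theorem B

**Proposition 5.2.** *If all primitive roots are simple, then $r=1$.*

*Proof.* Suppose that $r\ge2$. The closure of the orbit of $Y$ in the Chow variety has a $B$-fixed point, which must be $rX_w$. Choose a family of cycles $Y_t$ over a disc, with $Y_0=rX_w$ and with $Y_t$ a translate of $Y$ for $t\ne0$.

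Near any point of $X_w^{\rm sm}$, take coordinates $(z,n)$ with $X_w=\{n=0\}$. The total space of the family is a branched cover of degree $r$ of a polydisc in $(z,t)$, with points $n_1,\dots,n_r$. The power sums
$$F_k(z,t)=\sum_{i,j}(n_i-n_j)^k$$
are holomorphic, with values in the $k$-th symmetric power of the space of normal coordinates.

Make the base change $t\mapsto t^{r!}$. Near $(z,0)$, for $z$ outside a proper analytic subset, the cover then splits into distinct holomorphic sheets $n_i(z,t)$. Let $\mu$ be the least order in $t$ of their differences, and put
$$\nu^{ij}=t^{-\mu}(n_i-n_j)\big|_{t=0}.$$
The sheets agree modulo $t^\mu$. So $\mu$ is independent of the coordinates, and the $\nu^{ij}$ are intrinsically defined local sections of $\mathcal N$.

Power sums determine a finite multiset, so $\mu=\min_k\operatorname{ord}_t(F_k)/k$. Thus $\mu$ is constant on each chart, and hence on the connected manifold $X_w^{\rm sm}$. The sections $t^{-k\mu}F_k|_{t=0}$ glue to sections of $\operatorname{Sym}^k\mathcal N$ on $X_w^{\rm sm}$. So the $\nu^{ij}$ are branches in the sense of §2. Choose a nonzero one, $\nu=\nu^{ij}$.

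For $u\in U$, the cell $uC^w$ is transverse to $X_w$ at $uwB$. The group $B^-$ preserves $C^w$ and transforms $\chi_\alpha$ by affine maps. So Lemma 5.1 applies to $Y_t$ with $g$ a general element $u\in U$. By continuity, $\chi_\alpha\circ u^{-1}$ takes the same value at the points where the sheets $i$ and $j$ meet $uC^w$. The coefficient of $t^\mu$ in this equality gives $\nu_{e_\alpha}=0$ for every ascent $\alpha$.

Every other root of $N$ is the sum of an admissible pair. Lemma 2.1 and induction on height now give $\nu_{e_\eta}=0$ for all $\eta\in N$. So $\nu=0$, a contradiction. ∎

If $w$ has no pattern and no flexible pair, Lemma 2.2 and Proposition 5.2 give $r=1$. Theorem A then shows that $Y$ is a translate of $X_w$. The converse follows from Theorems A and C(1). This proves Theorem B. ∎

### 5.4. Proof of Theorem C(2)

In types $A,C,D,E$, Lemma 2.2 shows that all primitive roots are simple when there is no flexible pair. So $r=1$ by Proposition 5.2. It remains to bound $r$ in general.

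Put $YX_u=\bigcup_{gB\in Y}gX_u$, and define $w*u$ by $X_wX_u=X_{w*u}$. Let $Y'$ have class proportional to $[X_v]$, and let $s=s_\gamma$ be a simple reflection. Projection to $G/P_\gamma$ shows that $Y'X_s=Y'$ if $vs<v$. Otherwise $Y'X_s$ has class proportional to $[X_{vs}]$.

Hence, for each ascent $\alpha$ of $w$, the variety $D_\alpha=YX_{w^{-1}s_\alpha w_0}$ is a prime divisor of class $d_\alpha[X_{s_\alpha w_0}]$. An element with ascent $\alpha$ lies below $s_\alpha w_0$ in the right weak order. Therefore
$$YX_u\subset D_\alpha\quad\text{whenever }\alpha\text{ is an ascent of }w*u.\tag{5.1}$$

We have $gw_0B\in D_\alpha$ exactly when $Y$ meets $gX^{s_\alpha w}$. So, for general $g$, the number $d_\alpha$ counts the cosets $pB^-\in P_\alpha^-/B^-$ for which $p^{-1}$ moves a point of $g^{-1}Y\cap C^w$ into $C^{s_\alpha w}$. The function $\chi_\alpha$ extends to a $P_\alpha^-$-equivariant map $C^w\cup C^{s_\alpha w}\to\mathbb P^1$, with fibre $C^{s_\alpha w}$ over infinity. Each value of $\chi_\alpha$ thus contributes one coset. Lemma 5.1 gives $d_\alpha=1$.

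For any tuple $D=(D_\alpha)$ in the projective variety $\prod_\alpha|X_{s_\alpha w_0}|$, define
$$Z(D)=\{gB:\ gX_u\subset D_\alpha\text{ whenever }\alpha\text{ is an ascent of }w*u\}.$$
These sets form a closed $G$-equivariant family. The unique $B$-fixed tuple is $D^0=(X_{s_\alpha w_0})$.

If $v\not\le w$, take $u=v^{-1}w_0$. Then $v*u=w_0$, while $w*u\ne w_0$. So $vB\notin Z(D^0)$, and hence $Z(D^0)\subset X_w$. By semicontinuity, $\dim Z(D)\le\ell(w)$ for every $D$.

By (5.1), $Y$ is therefore an irreducible component of some $Z(D)$. Components of the fibres of a projective family have bounded degree, so $r$ is bounded. ∎

### 5.5. Proof of Theorem C(3)

In type $B_4$, take $(x_1,\dots,x_4)=(-3,1,-4,-2)$. The only ascent is $\alpha_2$. Both $\varepsilon_1-\varepsilon_3$ and $\varepsilon_2-\varepsilon_4$ lie in $N$, so there is no flexible pair.

Let $F_0\subset\mathbb C^9$ be the $B$-stable isotropic plane. Then $X_w$ is the preimage of the nine-dimensional Schubert variety of isotropic flags
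$$X'=\{\Lambda_1\subset\Lambda_4:\ \Lambda_1\perp F_0,\ \Lambda_4\cap F_0\ne0\}.$$
Write $\mathbb C^{10}=\mathbb C^9\oplus\mathbb Ce$ as an orthogonal sum. Let $\Lambda^+\supset\Lambda_4$ be the maximal isotropic subspace of $\mathbb C^{10}$ in a fixed family. For any plane $F\subset\mathbb C^9$, let $K_F$ be the conic of isotropic lines in $F\oplus\mathbb Ce$. Consider
$$\tilde Y_F=\{(\Lambda_1,\Lambda_4,v):\ \Lambda_1\perp F,\ \Lambda_1\not\subset F,\ v\in K_F,\ v\subset\Lambda^+\}.$$
As $F$ varies, these schemes form a family that is smooth over the family of conics, with irreducible fibres. Indeed, $\Lambda_1$ runs over the smooth locus of an irreducible five-dimensional quadric, and then $\Lambda^+$ runs over a $\mathbb P^3$.

For nondegenerate $F$ the conic is smooth, so $\tilde Y_F$ is irreducible. Forgetting $v$ is injective, because distinct points of a smooth conic are not orthogonal. Let $Y_F$ be the closure of the image.

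As $F$ specializes to $F_0$, the limit of $Y_F$ is supported on $X'$. The conic becomes a double line, and a general point of $X'$ determines $v$ uniquely. So the limit cycle is $2X'$. The preimage of $Y_F$ in $X$ is therefore a subvariety of class $2[X_w]$. ∎
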